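\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[breaklinks]{hyperref}

\title{Embedded Flexible Polyhedra Exist in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\section{Introduction}

Picture a closed shell of stiff flat plates, hinged to one another along their
boundaries. It is a \emph{flexible polyhedron} if it can change shape while every
plate keeps its own. Such shells are scarce: convex ones are rigid by Cauchy's
theorem, and so are generic ones \cite{Gluck,Fogelsanger}. In $\R^3$, Bricard
\cite{Bricard} found flexible octahedra, all of which cross themselves, and
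Connelly \cite{Connelly} found the first embedded example in 1977.
Self-intersecting examples exist in $\R^4$ \cite{Stachel00} and, by a theorem of
Gaifullin \cite{Gai14}, in every dimension; see also \cite{Stachel26}. Gaifullin
\cite{Gai15} further obtained embedded examples in the round spheres
$\mathbb S^n$ by slightly folding an equator. This has no Euclidean or hyperbolic
counterpart, and he records as open whether embedded flexible polyhedra exist in
$\R^n$ or in hyperbolic space $\mathbb H^n$ for $n\ge4$ \cite{Gai15,Gai17}.

We approach this problem through rigid origami, and work with two kinds of moving
hypersurface:
\begin{description}
\item[Sheets] A sheet is a polyhedral hypersurface that is a graph over
$\R^{n-1}$ and moves with rigid faces. It is embedded, but it is not closed.
\item[Flexors] A flexor is a closed, connected, embedded polyhedral hypersurface
that moves with rigid faces, and not as one rigid body.
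\end{description}
The difficulty lies in closing up. For instance, the product of Connelly's
surface with a segment is an embedded flexible tube in $\R^4$, but it gives no
way of sealing its two moving ends.

We prove that flexors exist in $\R^n$ for every $n\ge3$
(Theorem~\ref{thm:euclid}), and that arbitrarily small flexors exist in
$\mathbb H^n$ and $\mathbb S^n$ for every $n\ge 3$ (Theorem~\ref{thm:curved}).
This settles the problem in all dimensions.

Our starting point is the idea behind the hardness proofs of Akitaya, Demaine,
Horiyama, Hull, Ku and Tachi \cite{ADHHKT}. At a flat-foldable vertex of degree
four, the tangents of the half fold angles stay proportional
\cite{Bricard,Huffman}. Each crease therefore has a constant \emph{speed}, and one
can design a large mechanism, gadget by gadget, by choosing speeds. We do this in
any dimension, with a linear complementarity problem that turns a list of speeds
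and directions into a rigidly folding sheet. We then choose the speeds so that two
sheets coincide outside a bounded region, while inside it the first passes above
every hinge of the second.

Several ingredients come from earlier work. The coefficients in
Equation~\eqref{eq:h} are, up to transposition and scaling, those of Gaifullin's
cross-polytopes of the simplest type \cite{Gai14,Gai15}. Inversely proportional
half-angle tangents, which we also use, occur there and in discrete Voss surfaces
\cite{SBH}. Removing an intersection by denting a rigid face is Connelly's device
\cite{Connelly}. The existence and uniqueness argument for complementarity
problems is standard \cite{CPS}.

\subsection{Mathematical Model}

Let $\mathbb X^n$ be $\R^n$, $\mathbb H^n$, or an open hemisphere of
$\mathbb S^n$. We use the Klein and gnomonic charts for the last two, so that
geodesic simplices are straight. We abbreviate ``piecewise linear'' to PL.

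\begin{definition}[Embedded Polyhedron]
Let $\Sigma$ be a triangulated closed connected PL manifold of dimension $n-1$.
An \emph{embedded polyhedron} is an injective map $\Sigma\to\mathbb X^n$ that is
affine, in the chart, on every simplex.
\end{definition}

An embedded polyhedron remains embedded when its vertices are moved by
sufficiently small amounts.

\begin{definition}[Flexor]
A \emph{flexor} is a continuous family of embedded polyhedra
$P_t:\Sigma\to\mathbb X^n$, with $t$ in a nondegenerate interval, such that all
edge lengths are constant and no two members differ by an isometry of
$\mathbb X^n$.
\end{definition}

Throughout, $d=n-1\ge2$ and $\R^n=\R^d\times\R$. The vertical unit vector is $e$,
and $u$ is a fixed unit vector in $\R^d$. We write $B(p,r)$ for a closed ball in
$\R^d$.

\section{Pleat Basics}

\subsection{Pleats and Their Speeds}

\begin{definition}[Pleat System]
A \emph{pleat system} is a finite set of \emph{pleats}, divided into families $1$
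and $2$. Pleat $j$ has a nonzero vector $v_j\in\R^d$, an \emph{offset}
$c_j\in\R$, and a \emph{range} $R_j$, which is the closed interval between $0$ and
some real number $J_j$. Its \emph{speed} is $\lambda_j=|v_j|$. Pleats of the same
family must have different speeds.
\end{definition}

Fix a small $\eps>0$. At time $t>0$, let $s_j=\eps t$ in family $1$ and
$s_j=\eps/t$ in family $2$. Given $x\in\R^d$ and real \emph{amplitudes}
$\beta=(\beta_j)$, put
\[
D_j=1+s_j^2\lambda_j^2,\qquad m_j=\frac{4s_j^2}{D_j},\qquad
r_j=\frac{2s_j(e-s_jv_j)}{D_j},\qquad
F_t(x,\beta)=x+\sum_j\beta_jr_j .
\]
Pleats act on one another through a matrix $H$ that does not depend on $t$. Let
\begin{equation}\label{eq:h}
h(v,w)=\frac{2\,v\cdot(v-w)}{|v|^2-|w|^2},\qquad
E_{jk}=\frac{2\eps^2(1+\eps^2v_j\cdot v_k)}{1-\eps^4\lambda_j^2\lambda_k^2}.
\end{equation}
Set $H_{jj}=1$. For $j\ne k$, set $H_{jk}=h(v_j,v_k)$ if the two pleats are in the
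same family, and $H_{jk}=-\lambda_j^2E_{jk}$ otherwise. Thus pleats of one family
interact strongly when their speeds are close, whereas the two families interact
only to order $\eps^2$.

\begin{definition}[Solution]
The \emph{drive} of pleat $j$ is $g_j=v_j\cdot x-c_j-(H\beta)_j$. The amplitudes
$\beta$ are a \emph{solution at $x$} if, for all $j$,
\begin{equation}\label{eq:lcp}
\beta_j\in R_j,\qquad g_j>0\ \Rightarrow\ \beta_j=\max R_j,\qquad
g_j<0\ \Rightarrow\ \beta_j=\min R_j .
\end{equation}
A pleat is \emph{tight} at $x$ if its drive in the solution is zero.
\end{definition}

For a single pleat with $c=0$ and $J>0$, the solution is $v\cdot x$ truncated to
$[0,J]$. Then $F_t$ folds $\R^d$ into a step, along two parallel creases whose
half fold angles have tangent $\pm s\lambda$. So $\lambda$ is a folding speed in
the sense of \cite{ADHHKT}.

\subsection{Assembly: Pleated Sheets}

\begin{theorem}[Pleat Systems Fold Rigidly]\label{thm:sheet}
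Fix the vectors $v_j$. For all sufficiently small $\eps$, the following hold for
all offsets and ranges.
\begin{enumerate}
\item There is a unique solution $\beta(x)$ at each $x$. It is a PL function of
$x$ and the offsets, with a Lipschitz constant depending only on the vectors.
\item Finitely many convex polyhedra, called \emph{cells}, cover $\R^d$. On each
cell, $f_t(x)=F_t(x,\beta(x))$ is affine and $|f_t(x)-f_t(x')|$ is independent of
$t$. If $\beta$ is affine near $x$, then $x$ is interior to a cell.
\item The horizontal part $\pi$ of $f_1$ is a PL homeomorphism of $\R^d$. Hence
$f_1(\R^d)$ is a graph.
\end{enumerate}
\end{theorem}

We call $x$ a \emph{hinge point} if $\beta$ is not affine near $x$. The proof of
Theorem~\ref{thm:sheet} rests on two lemmas.

\begin{lemma}[Speed Identity]\label{lem:identity}
For all $x$ and $\beta$,
\[
|F_t(x,\beta)|^2=|x|^2+4\sum_{(j,k)}E_{jk}\beta_j\beta_k
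-\sum_jm_j\beta_j\bigl(v_j\cdot x-(H\beta)_j\bigr),
\]
where the first sum is over $j$ in family $1$ and $k$ in family $2$.
\end{lemma}

\begin{proof}
We have $2x\cdot r_j=-m_j\,v_j\cdot x$, $|r_j|^2=m_j$, and
\[
2r_j\cdot r_k=\frac{8s_js_k(1+s_js_k\,v_j\cdot v_k)}{D_jD_k}.
\]
For distinct pleats of one family, $H_{jk}+H_{kj}=2$ and
$\lambda_k^2H_{jk}+\lambda_j^2H_{kj}=2v_j\cdot v_k$. Therefore
$2r_j\cdot r_k=m_jH_{jk}+m_kH_{kj}$. For pleats of different families,
$s_js_k=\eps^2$ and
\[
\frac{1-\eps^4\lambda_j^2\lambda_k^2}{D_jD_k}
=1-\frac{\lambda_j^2m_j}4-\frac{\lambda_k^2m_k}4 .
\]
Therefore $2r_j\cdot r_k=4E_{jk}+m_jH_{jk}+m_kH_{kj}$. Expanding $|F_t|^2$ gives
the identity.
\end{proof}

\begin{lemma}\label{lem:minors}
For a single family, $z^{\mathsf T}Hz=(\sum_jz_j)^2$ for all $z$, and all principal
minors of $H$ are positive.
\end{lemma}

\begin{proof}
The first claim is the relation $H_{jk}+H_{kj}=2$. It shows that $H$ has no
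negative real eigenvalue. If $Hz=0$, then Lemma~\ref{lem:identity} gives
$F_t(0,z)=0$ for all $t$. The vertical coordinate yields
$\sum_jz_j/(1+s^2\lambda_j^2)=0$ for all $s>0$, so $z=0$ because the speeds differ.
Hence $\det H>0$. A principal submatrix is the matrix of a subsystem, so the same
applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheet}]
The solutions at $x$ are the fixed points of the map that sends $\beta$ to the
point of $\prod_jR_j$ nearest to $\beta+g$. One exists by Brouwer's theorem.

Fiedler and Pt\'ak \cite{FP} showed that a real matrix $H$ has all principal minors
positive if and only if each $z\ne0$ has a coordinate with $z_j(Hz)_j>0$. At
$\eps=0$ our matrix is block diagonal, and has this property by
Lemma~\ref{lem:minors}. By compactness there is $\alpha>0$ such that
$\max_jz_j(Hz)_j\ge\alpha|z|^2$ for all $z$ and all small $\eps$. Let $\beta,\beta'$
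be solutions for two vectors $q,q'$ of the form $(v_j\cdot x-c_j)_j$, and let
$z=\beta-\beta'$. Conditions~\eqref{eq:lcp} give $z_j(g_j-g_j')\ge0$, that is,
$z_j(Hz)_j\le z_j(q_j-q_j')$. So $|z|\le|q-q'|/\alpha$. This proves uniqueness and
the Lipschitz bound.

A \emph{state} $\sigma$ consists of a set of \emph{active} pleats, for which we
impose $g_j=0$, and a choice of an endpoint of $R_j$ as the amplitude of every other
pleat. Since principal minors are nonzero, these equations determine an affine
function $\beta^\sigma$ of $x$ and the offsets. Every solution belongs to some
state, so $\beta$ is PL. The cell of $\sigma$ is $\{x:\beta(x)=\beta^\sigma(x)\}$.
It is cut out by the linear inequalities that say $\beta^\sigma(x)$ is a solution.

Apply Lemma~\ref{lem:identity} to the difference of $(x,\beta)$ and $(x',\beta')$
for two points of one cell. The only terms that involve $t$ are
$m_j(\beta_j-\beta_j')(g_j-g_j')$, and each of them vanishes. If $\beta$ is affine
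on an open ball, then for each $j$ either $g_j$ vanishes on the ball, or $\beta_j$
equals an endpoint on an open subset and hence on the whole ball. So the ball lies
in a cell.

Finally, $\pi$ differs from the identity by a PL map with Lipschitz constant
$O(\eps^2)$, so it is a homeomorphism.
\end{proof}

\begin{lemma}[Hinge Planes]\label{lem:planes}
For each system with a single family there are finitely many hyperplanes, its
\emph{hinge planes}, with this property: if the offsets are changed by at most
$\delta$, then all hinge points lie within $O(\delta)$ of these hyperplanes.
\end{lemma}

\begin{proof}
Take all hyperplanes $\{\beta^\sigma_j=\beta^{\sigma'}_j\}$ for which the two sides
have different gradients in $x$. Changing the offsets translates them by
$O(\delta)$. Near a point $x$, only states with $\beta^\sigma(x)=\beta(x)$ occur. If
$x$ is on none of the translated hyperplanes, these states all give the same affine
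function.
\end{proof}

\subsection{The Response to a Thin Pleat}

Take a system with a single family, and imagine adding a pleat with vector $w$,
offset $c$ and a tiny range. Its drive will be close to the \emph{probe function}
\[
\omega_{w,c}(x)=w\cdot x-c-\sum_kh(w,v_k)\,\beta_k(x).
\]
Where the old pleats have active set $S$, an increase in the new amplitude changes
the sum of all amplitudes at the rate
\[
\rho_S(w)=1-\mathbf 1^{\mathsf T}H_S^{-1}\bigl(h(v_j,w)\bigr)_{j\in S},
\]
where $H_S$ is the principal submatrix on $S$. We call $\rho_S(w)$ the
\emph{response}. It is continuous in $w$ as long as $|w|$ is not the speed of a
pleat in $S$. The height of $f_1$ is approximately $2\eps\sum_j\beta_j$, so the next
lemma says that a fast pleat pushes the sheet up.

\begin{lemma}\label{lem:response}
If $w\neq 0$ and $|w|>\lambda_j$ for all $j\in S$, then $\rho_S(w)>0$.
\end{lemma}

\begin{proof}
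Let $H$ be the matrix of $S$ together with $w$, and give $w$ the index $0$. Let $z$
be the vector with $z_0=1$ and $(Hz)_j=0$ for $j\in S$. Then $\rho_S(w)=\sum_jz_j$.
By Lemma~\ref{lem:minors}, $\rho_S(w)^2=z^{\mathsf T}Hz=(Hz)_0$, which is nonzero
because $H$ is invertible. For the same reason $\rho_S(aw)\ne0$ for all $a\ge1$. As
$a\to\infty$ we have $h(v_j,aw)\to0$, so $\rho_S(aw)\to1$.
\end{proof}

\section{Flexors Exist in Every Euclidean Space}\label{sec:euclid}

\begin{theorem}[Euclidean Flexors]\label{thm:euclid}
For every $n\ge3$ there is a flexor in $\R^n$.
\end{theorem}

We build a \emph{top} and a \emph{bottom} sheet from three kinds of gadget.
\begin{enumerate}
\item Both sheets contain two \emph{basins}, one in each family. A basin bends the
path of an additional pleat until it encloses a bounded region.
\item Over each basin, the top sheet has one additional thin pleat, the
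\emph{lid}. It raises the enclosed region, except in a small set called the
\emph{neck}. We put each neck in the flat middle of the other basin.
\item In the neck of one family, the top sheet may sink through the bottom sheet.
\emph{Dikes} from the other family lift it along the hinges there. A dike is a
bundle of many thin pleats of different speeds. They run together across the neck,
where their effects add up. Outside the flat middle of their own basin they
disperse, and the lid outweighs them.
\end{enumerate}
Inside the enclosed region, the sheets will then meet only in the interiors of rigid
faces of the bottom sheet, and we dent those faces out of the way.

\subsection{The Gadgets}

\subsubsection{Basins}

\begin{lemma}[Basin]\label{lem:basin}
There exist a system with a single family, a pair $(w_0,c_0)$, and a nondegenerate
compact interval $I\subset(0,\infty)$ as follows. The speeds of the system and
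$|w_0|$ are all different and lie outside $I$. Write $\omega_0=\omega_{w_0,c_0}$ and
\[
L=\{x\in B(0,4):\omega_0(x)\ge0\},\qquad
Z=\{x\in L:\text{some pleat with $\lambda_j>|w_0|$ is tight at $x$}\}.
\]
Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $B(0,1)$ we have $\beta=0$ and $\omega_0>0$, and no pleat is tight.
\item If $x\in B(0,4)$ and $\beta(x)=0$, every pleat tight at $x$ has speed less than
$\min I$.
\item $L\subset B(0,2)$ and $Z\subset B(u,1/3)$.
\item Let $\mu\in I$, $|\xi|=1$, $|a|\le1$ and $x\in B(0,4)$. If
$\omega_{\mu\xi,\mu a}(x)\ge0$, then $\omega_0(x)>0$ and $x\notin Z$.
\end{enumerate}
\end{lemma}

This system is the basin, and the compact set $Z$ is its neck.

\begin{proof}
Let $\Lambda=10^4$, and choose $\theta>0$ with
$((1+\theta)^2-1)(1+\Lambda)^2\le10^{-4}$. Choose unit vectors $\nu_1,\dots,\nu_N$ so
dense that $|X|\le(1+\theta)\max_k\nu_k\cdot X$ for all $X\in\R^d$. The basin depends
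on a small $\tau>0$. It has $N$ \emph{walls} and three \emph{closers}, named $+$, $-$
and $*$. The last column of the table defines the range of each pleat, as its
variable $b$ runs over $[0,\Lambda]$.
\[
\begin{array}{c|c|c|c|c}
\text{pleat}&\text{direction}&\text{squared speed}&\text{offset}&\text{amplitude}\\
\hline
k=1,\dots,N&\nu_k&1-\tau^k&1&\tau^kb_k/2\\
+&u&1+\tau^{N+2}&-5&-\tau^{N+2}b_+/2\\
-&-u&1+\tau^{N+3}&-5&-\tau^{N+3}b_-/2\\
{*}&-u&1+\tau^{N+1}+\tau^{N+2}&-\Lambda&-\tau^{N+2}b_*/2
\end{array}
\]
Let $w_0$ have direction $u$ and squared length $1+\tau^{N+1}$, let $c_0=-50$, and let
$I=[1,\sqrt{1+\tau^{N+4}}]$. The only pleat faster than $w_0$ is $*$.

If $\beta=0$, the walls have negative drive on $B(0,1)$ and the closers have positive
drive on $B(0,4)$. Zero is the lower endpoint of the range of a wall and the upper
endpoint of the range of a closer. This proves (a) and (b).

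Suppose that (c) or (d) fails for a sequence $\tau\to0$. Pass to a subsequence along
which the offending $x$, the variables $b$ of its solution, and (for (d)) $\xi$ and
$a$ all converge. We show that the limit satisfies the conclusions with room to
spare, which is a contradiction.

\medskip\noindent\emph{The limiting drives.}
Let $v$ be any of the vectors in use other than $v_k$, and let $\psi$ be its angle
with $v_k$. Then
\[
h(v,v_k)\,\beta_k=\bigl(1-\cos\psi+o(1)\bigr)\,\frac{2\beta_k}{|v|^2-\lambda_k^2}.
\]
The last fraction tends to $b_k$ in the following cases, and to $0$ in all others:
\begin{itemize}[nosep]
\item $k$ is a wall, and $v$ is not the vector of an earlier wall;
\item $k=+$ and $v=v_-$;
\item $k=\pm$ and $|v|\in I$;
\item $k=*$ and $v=w_0$.
\end{itemize}
The diagonal terms $H_{kk}\beta_k$ also tend to $0$. For $0\le k\le N$, put
\[
X_k=x+\sum_{i=1}^kb_i\nu_i,\qquad T_k=\sum_{i=1}^kb_i,\qquad X=X_N,\qquad T=T_N .
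\]
In the limit we obtain
\begin{align*}
g_k&=\nu_k\cdot X_{k-1}-T_{k-1}-1\qquad(1\le k\le N),\\
g_+&=u\cdot X-T+5,\\
g_-&=-u\cdot X-T+5-2b_+,\\
g_*&=-u\cdot X-T+\Lambda,\\
\omega_0&=u\cdot X-T+50-2b_*,\\
\omega_{\mu\xi,\mu a}&=\xi\cdot X-T-a-(1-\xi\cdot u)\,b_+-(1+\xi\cdot u)\,b_- .
\end{align*}
Conditions~\eqref{eq:lcp} pass to the limit. For a wall, $b>0$ implies $g\ge0$, and
$b<\Lambda$ implies $g\le0$. For a closer, $b>0$ implies $g\le0$, and $b<\Lambda$
implies $g\ge0$. Note that $|X|\le4+T$, and that $\nu\cdot X_k-T_k$ is nonincreasing
in $k$ for every unit vector $\nu$.

\medskip\noindent\emph{Property (c).}
Assume $\omega_0\ge0$. Then $2b_*\le54$, so $g_*\ge0$. Adding $\omega_0$ and $g_*$
gives $2T\le\Lambda+50$. Hence every wall has $b_k<\Lambda$, so $g_k\le0$ and
$b_kg_k=0$. From $g_k\le0$ we get $\nu_k\cdot X\le1+T$ for all $k$, so
$|X|\le(1+\theta)(1+T)$. The quantity $|X_k|^2-(1+T_k)^2$ changes at step $k$ by
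$2b_kg_k=0$. Therefore
\[
|x|^2-1=|X|^2-(1+T)^2\le10^{-4},
\]
and in particular $|x|<2$.

Assume in addition that $g_*=0$. Then $\Lambda=u\cdot X+T\le4+2T$, so $T\ge4998$.
A wall with $b_k>0$ has $\nu_k\cdot x\ge\nu_k\cdot X_{k-1}-T_{k-1}=1$, and so
$|\nu_k-x|^2\le|x|^2-1\le10^{-4}$. It follows that $|X-(1+T)x|\le T/100$. Since
$u\cdot X\ge T-50$, we get
\[
u\cdot x\ge\frac{0.99\,T-50}{1+T}>0.97 .
\]
Thus $|x-u|^2<2.0001-1.94<1/9$.

\medskip\noindent\emph{Property (d).}
Assume $\omega_{\mu\xi,\mu a}\ge0$, so that $\xi\cdot X\ge T-1$. One of the closers
$\pm$ has a direction $u'$ with $\xi\cdot u'\le0$. Its variable $b$ is at most $5$,
so its drive is nonnegative, and therefore $u'\cdot X\ge T-5$. Adding,
\[
2T-6\le|\xi+u'|\,|X|\le\sqrt2\,(4+T).
\]
Hence $T<20$ and $|X|<24$. Then $g_*>0$, so $b_*=0$ and $\omega_0>6$.
\end{proof}

Fix one such basin. Both sheets contain it in family $1$, and its image under the
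point reflection $x\mapsto u-x$ in family $2$. To treat the two alike, put
$x^{(1)}=x$ and $x^{(2)}=u-x$, and specify all pleats of family $i$ in the coordinate
$x^{(i)}$. Thus a pleat $(v,c)$ of family $2$ has true vector $-v$ and true offset
$c-v\cdot u$. Let $L_i$ and $Z_i$ be the two copies of $L$ and $Z$. Then
\[
Z_1\subset B(u,1/3),\qquad Z_2\subset B(0,1/3),
\]
so each neck lies where the other basin satisfies (a). We work in the ball
$\Omega=B(u/2,3)$. On it $|x^{(i)}|\le4$, and it contains $L_1\cup L_2$ in its
interior. By an \emph{isolated} basin we mean one taken without any other pleats.

By Lemma~\ref{lem:response} and compactness, there are constants
$0<\rho_-<\rho_+$ with the following property. For every set $S$ of pleats of a basin
and every $w$ with $|w|\in I\cup\{|w_0|\}$,
\begin{equation}\label{eq:rho}
|\rho_S(w)|<\rho_+,\qquad\text{and}\qquad
\rho_S(w)>\rho_-\ \text{ if $|w|>\lambda_j$ for all $j\in S$}.
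\end{equation}

\subsubsection{Lids}

Each family has one lid, with vector $w_0$ and offset $c_0$. Its range is $[0,\eps]$
on the top sheet and $\{0\}$ on the bottom sheet. So the lids have no effect on the
bottom sheet, although their drives are defined there.

\subsubsection{Dikes}

Let $\mathcal H_i$ be the set of hinge planes of the isolated basin $i$ that meet
$Z_i$. Choose, in this order, a positive integer $Q$, a number $\gamma$ and an integer
$M$ with
\begin{equation}\label{eq:constants}
Q\ge2(2N+7)\max_i|\mathcal H_i|,\qquad
\gamma=\frac{\rho_-}{2Q\rho_+},\qquad M\gamma\rho_->\rho_+ .
\end{equation}
A hyperplane in $\mathcal H_{3-i}$ has two descriptions as $\{\xi\cdot x^{(i)}=a\}$
with $|\xi|=1$, and both have $|a|\le1/3$. For each description we add $M$ \emph{dike
pleats} to family $i$. They have vectors $\mu\xi$, where all the speeds $\mu\in I$ used
in the family are different. Each has range $[0,\gamma\eps]$ on both sheets, and offset
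\[
\mu(a-2\sqrt\eps)\ \text{ on the top sheet},\qquad
\mu(a+\sqrt\eps)\ \text{ on the bottom sheet}.
\]

We call lids and dike pleats \emph{thin}. For a thin pleat $j$ of family $i$, let
$\omega_j(x)$ be the corresponding probe function of the isolated basin:
$\omega_0(x^{(i)})$ for the lid, and $\omega_{\mu\xi,\mu a}(x^{(i)})$ for a dike pleat.
These functions do not depend on $\eps$.

\begin{lemma}[Dispersion]\label{lem:dispersion}
If the solution of the isolated basin $i$ at $p$ is nonzero, then $\omega_j(p)=0$ for
at most $Q$ dike pleats $j$ of family $i$.
\end{lemma}

\begin{proof}
Fix a description $(\xi,a)$, and regard
\[
\omega_{\mu\xi,\mu a}(p^{(i)})=\mu(\xi\cdot p^{(i)}-a)
-\sum_k\beta_k\,\frac{2\mu(\mu-\xi\cdot v_k)}{\mu^2-\lambda_k^2}
\]
as a rational function of $\mu$. If $\beta_k\ne0$, the $k$th term has a pole at
$\lambda_k$ or at $-\lambda_k$, which no other term can cancel. So the function is not
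identically zero. The basin has $N+3$ pleats, so the numerator has degree at most
$2N+7$. There are $2|\mathcal H_{3-i}|$ descriptions.
\end{proof}

\subsection{The Proof (Closing Up)}

All vectors are now fixed, and $\eps$ is chosen last. Constants in $O(\cdot)$ may depend
on everything chosen so far. To have general position available, we allow each offset
to be \emph{adjusted} by at most $\eps$, by the same amount on both sheets. The two
lemmas below hold for all such adjustments. Superscripts $+$ and $-$ now refer to the
top and bottom sheets.

Give the thin pleats arbitrary amplitudes in $[0,\eps]$, and let the basin pleats satisfy
\eqref{eq:lcp}. Each basin then solves its isolated system with offsets changed by
$O(\eps)$. By Theorem~\ref{thm:sheet}, its amplitudes and drives are within $O(\eps)$ of
their isolated values. Consequently the drives of the thin pleats are
\begin{equation}\label{eq:drives}
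g_j=\omega_j(x)+O(\eps)+
\begin{cases}
0&\text{for a lid},\\
2\mu\sqrt\eps&\text{for a dike pleat with its top offset},\\
-\mu\sqrt\eps&\text{for a dike pleat with its bottom offset}.
\end{cases}
\end{equation}
Let $\varphi(x)$ be the larger of the two lid drives on the bottom sheet.

\begin{lemma}[Common Boundary]\label{lem:agree}
For small $\eps$, we have $\varphi>0$ on $B(0,1)\cup B(u,1)$ and $\varphi<0$ on
$\partial\Omega$. Let $x\in\Omega$. If $\varphi(x)\le0$, then $\beta^+(x)=\beta^-(x)$, and
all dike pleats have negative drive at $x$ on both sheets. If $\varphi(x)>0$, then some
lid has positive amplitude at $x$ on the top sheet.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:basin}(a,c) and \eqref{eq:drives}. By
Lemma~\ref{lem:basin}(d) and compactness, there is $\alpha>0$ such that wherever in
$\Omega$ a lid has $\omega_j\le\alpha$, all dike pleats of its family have
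$\omega_j\le-\alpha$. So if both lids have nonpositive drive at $x$ on one of the sheets,
then every dike pleat has negative drive there, with either of its offsets.

If $\varphi(x)\le0$, it follows that $\beta^-(x)$ also satisfies \eqref{eq:lcp} for the top
sheet, and uniqueness gives $\beta^+(x)=\beta^-(x)$. Conversely, suppose both lids have
amplitude zero on the top sheet. Their drives are then nonpositive, so $\beta^+(x)$ is also
the solution for the bottom sheet, and $\varphi(x)\le0$.
\end{proof}

At time $1$ both sheets are graphs. For $x\in\Omega$, let $x^+$ be the point with
$\pi^+(x^+)=\pi^-(x)$, and define the \emph{gap} $\Gamma(x)$ by
\[
f_1^+(x^+)-f_1^-(x)=\Gamma(x)\,e .
\]
The amplitudes are bounded, so $x^+=x+O(\eps^2)$. The homeomorphisms $\pi^\pm$ agree on
$\partial\Omega$, and hence map $\Omega$ onto the same set. They also agree on
$\Omega\cap\{\varphi\le0\}$. Therefore $x\mapsto x^+$ maps $\Omega\cap\{\varphi>0\}$ onto
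itself. Put $U=B(0,2/5)\cup B(u,2/5)$.

\begin{lemma}[Clearance]\label{lem:gap}
For small $\eps$, every $x\in\Omega$ with $\varphi(x)>0$ and $\Gamma(x)\le0$ lies in $U$ and
is not a hinge point of the bottom sheet.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $x$ for a sequence $\eps\to0$. We may assume that
$x\to p\in\Omega$. All statements below hold far enough along the sequence.

\medskip\noindent\emph{Step 1: a formula for the gap.}
Let $\eta^+$ be the vector of thin amplitudes of the top sheet at $x^+$, and $\eta^-$ that
of the bottom sheet at $x$. Then $\eta_j^+\ge\eta_j^-$ for all $j$. For a lid this holds
because $\eta_j^-=0$. For a dike pleat, the top drive at $x^+$ exceeds the bottom drive at
$x$ by \eqref{eq:drives}, so the former is positive or the latter is negative.

Freeze the thin amplitudes at a constant vector $\eta$, and let the basin pleats satisfy
\eqref{eq:lcp}. For them, $\eta$ is a change of offsets. By Theorem~\ref{thm:sheet}, the
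image under $F_1$ is a graph; write $2\eps\,G(Y,\eta)$ for its height over $Y\in\R^d$. The two
sheets have the same basins and the same vectors, so
\[
\Gamma(x)/(2\eps)=G(Y,\eta^+)-G(Y,\eta^-),\qquad Y=\pi^-(x).
\]
Each state of the basin pleats holds on a polyhedron of pairs $(Y,\eta)$, where $G$ is given
by an affine formula. The coefficient of $\eta_j$ in that formula is
$\rho_S(v_j)+O(\eps^2)$, where $S$ is the set of active basin pleats in the family of $j$.
Indeed, $G=\sum_k\beta_k/(1+\eps^2\lambda_k^2)$, summed over all pleats; the entries of $H$
between the families are $O(\eps^2)$; and keeping $Y$ fixed moves the underlying point of
$\R^d$ at rate $O(\eps^2)$.

Along the segment from $(Y,\eta^-)$ to $(Y,\eta^+)$, the underlying point stays within
$O(\eps^2)$ of $x$. So a basin pleat can be active there only if it is tight at $p$ in its
isolated basin. Integrating along the segment and using \eqref{eq:rho}, we get
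\[
\frac{\Gamma(x)}{2\eps}=C_1+C_2,\qquad
C_i=\sum_{\text{thin $j$ in family $i$}}\bar\rho_j\,(\eta_j^+-\eta_j^-).
\]
Here $|\bar\rho_j|\le\rho_+$. Moreover $\bar\rho_j\ge\rho_-$ if $j$ is faster than every pleat
of its isolated basin that is tight at $p$.

\medskip\noindent\emph{Step 2: away from its neck, the lid dominates.}
Let $\ell_i\ge0$ be the entry of $\eta^+$ for lid $i$. We claim that
\begin{equation}\label{eq:lidwins}
p\notin Z_i\quad\Longrightarrow\quad C_i\ge\rho_-\ell_i/2 .
\end{equation}
If $p\notin L_i$, all thin pleats of family $i$ have $\omega_j(p)<0$ by
Lemma~\ref{lem:basin}(d), so $C_i=\ell_i=0$.

Let $p\in L_i\setminus Z_i$. The lid contributes at least $\rho_-\ell_i$. A dike pleat with
$\omega_j(p)\ne0$ has $\eta_j^+=\eta_j^-$ and contributes nothing. We may therefore assume that
some dike pleat of family $i$ has $\omega_j(p)=0$, and then $\ell_i=\eps$ by
Lemma~\ref{lem:basin}(d). If the solution of the isolated basin vanishes at $p$, all dike
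contributions are nonnegative by Lemma~\ref{lem:basin}(b). Otherwise, by
Lemma~\ref{lem:dispersion}, they add up to at least $-Q\rho_+\gamma\eps=-\rho_-\eps/2$. This
proves \eqref{eq:lidwins}.

Since $\varphi(x^+)>0$, Lemma~\ref{lem:agree} gives $\ell_1+\ell_2>0$. As $\Gamma(x)\le0$, the
point $p$ must lie in a neck. By symmetry, say $p\in Z_1$. Then $x\in U$, so our counterexample
$x$ is a hinge point of the bottom sheet.

\medskip\noindent\emph{Step 3: the hinge lies under a dike.}
We claim that $x$ is within $\frac32\sqrt\eps$ of a hyperplane in $\mathcal H_1$. Suppose not,
along a subsequence. Near $p$, the pleats of basin $2$ have nonzero drive by
Lemma~\ref{lem:basin}(a), and the dike pleats of family $1$ have negative drive by
Lemma~\ref{lem:basin}(d). A dike pleat of family $2$ has
\begin{equation}\label{eq:straight}
\omega_j(x)=\mu(\xi\cdot x^{(2)}-a)
\end{equation}
near $p$, so its bottom drive at $x$ is nonzero by \eqref{eq:drives} and our supposition.

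Hence all bottom amplitudes other than those of basin $1$ are constant near $x$. It follows that
$x$ is a hinge point of the isolated basin $1$ with offsets changed by $O(\eps)$. By
Lemma~\ref{lem:planes}, $x$ is within $O(\eps)$ of a hinge plane, which we may take to be fixed.
That plane contains $p$, so it belongs to $\mathcal H_1$. This contradiction proves the claim.

\medskip\noindent\emph{Step 4: in the neck, the dike dominates.}
One of the two descriptions of the hyperplane from Step~3 satisfies
$-\frac32\sqrt\eps\le\xi\cdot x^{(2)}-a\le0$. By \eqref{eq:drives} and \eqref{eq:straight}, its
$M$ dike pleats have $\eta_j^+=\gamma\eps$ and $\eta_j^-=0$. No pleat of basin $2$ is tight at
$p$, so $\bar\rho_j\ge\rho_-$ throughout family $2$. Thus $C_2\ge M\rho_-\gamma\eps$. In family
$1$ only the lid contributes, so $C_1\ge-\rho_+\eps$. Now \eqref{eq:constants} gives
$\Gamma(x)>0$, a contradiction.
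\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Choose $x_*\in B(u/2,1/20)$ on no hyperplane of $\mathcal H_1\cup\mathcal H_2$, and then fix a
small $\eps$.

\medskip\noindent\emph{The manifold.}
The solution $\beta^-$ does not depend on the lid offsets, so adjusting both by the same amount
adds a constant to $\varphi$. Triangulate a cube containing $\Omega$ so that $\varphi$ is affine
on each simplex. After an arbitrarily small adjustment, $\varphi$ vanishes at no vertex. Then
$\Omega\cap\{\varphi\ge0\}$ is a compact PL $d$-manifold with boundary $\Omega\cap\{\varphi=0\}$.
Let $K$ be its component containing $B(0,1)\cup B(u,1)$. Let $\Sigma$ consist of a top and a
bottom copy of $K$, glued along $\partial K$. It is a closed connected PL manifold.

\medskip\noindent\emph{The embedding.}
The set $W=\{x\in U:\Gamma(x)\le0\}$ is compact. By Lemma~\ref{lem:gap}, it contains no hinge
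point of the bottom sheet, and $\Gamma>0$ on the rest of the interior of $K$. The hinge points
form a closed set. So there is a PL function $\chi\ge0$ on $K$ with $\Gamma+\chi>0$ on $W$,
whose support avoids $\partial K$, $x_*$ and the hinge points of the bottom sheet. Define
\[
P_1=f_1^+\ \text{ on the top copy},\qquad P_1=f_1^--\chi e\ \text{ on the bottom copy}.
\]
These agree on $\partial K$ by Lemma~\ref{lem:agree}. Each is injective and has a graph as its
image. Since $\Gamma+\chi>0$ on the interior of $K$, the interior of the bottom copy lies strictly
below the top sheet. So $P_1$ is injective.

Triangulate $K$ so that $x_*$ is a vertex, $\chi$ is affine on each simplex, and each simplex lies
in a cell of each sheet. After a barycentric subdivision, the two copies triangulate $\Sigma$, and
$P_1$ is an embedded polyhedron.

\medskip\noindent\emph{The motion.}
For a $d$-dimensional cell of the bottom sheet, Theorem~\ref{thm:sheet} gives a unique
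orientation-preserving isometry $A_t$ of $\R^n$ with $f_t^-=A_t\circ f_1^-$ on the cell. It depends
continuously on $t$. On the part of the bottom copy in this cell, let $P_t=A_t\circ P_1$. The
function $\chi$ vanishes on cell boundaries and on $\partial K$, so $P_t=f_t^-$ there and the
definitions agree. On the top copy let $P_t=f_t^+$. The two copies still match along $\partial K$,
because $\beta^+=\beta^-$ there. All edge lengths are constant, and $P_t$ is embedded for $t$
near $1$.

\medskip\noindent\emph{The motion is not rigid.}
At $x_*$, the basin amplitudes vanish on both sheets by Lemma~\ref{lem:basin}(a). By
\eqref{eq:drives}, the dike amplitudes are equal on the two sheets, and both lids have amplitude
$\eps$ on the top sheet. Let $\lambda=|w_0|$, and let $E=O(\eps^2)$ be the coefficient $E_{jk}$ of
the two lids. By Lemma~\ref{lem:identity}, the squared distance between the two copies of $x_*$ is
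\[
4E\eps^2+\eps^2(1-\lambda^2E)
\left(\frac{4\eps^2t^2}{1+\eps^2\lambda^2t^2}+\frac{4\eps^2}{t^2+\eps^2\lambda^2}\right).
\]
This is a nonconstant rational function of $t$, so it is strictly monotone on some interval
$[1,t_1]$. For $t_1$ close to $1$, the family $P_t$ on this interval is a flexor.
\end{proof}

\section{Small Flexors Exist in Hyperbolic and Spherical Space}

\begin{theorem}[Curved Flexors]\label{thm:curved}
For every $n\ge3$, there are flexors of arbitrarily small diameter in $\mathbb H^n$ and in
$\mathbb S^n$.
\end{theorem}

A pleat with $\beta_j=J_j$ acts as a translation, which curved spaces lack. We therefore replace the
bound $J_j$ by a partner of nearly the same speed, and then perturb the Euclidean flexor one vertex
at a time.

\begin{proof}
Keep $\eps$ and the two sheets of Section~\ref{sec:euclid}.

\medskip\noindent\emph{Equations for the vertices.}
Let $J_j\ne0$ be the nonzero endpoint of the top range of pleat $j$. On either sheet, put $y_j=g_j$
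where $\beta_j=J_j$, and $y_j=0$ elsewhere. Consider the following affine equations in the unknowns
$(x,\beta,y)$:
\[
\text{(i) }\beta_j=0,\qquad\text{(ii) }g_j-y_j=0,\qquad
\text{(iii) }y_j=0,\qquad\text{(iv) }\beta_j-J_j=0 .
\]
For each cell and each $j$, one of the pairs \{i,\,iii\}, \{ii,\,iii\}, \{ii,\,iv\} holds throughout
the cell. Fix such pairs, and call them the \emph{equations of the cell}.

We may assume that, at every point of either sheet, the equations that hold there have linearly
independent linear parts. Indeed, (i) and (iv) never hold together, so any dependence involves an
equation (ii). The offset $c_j$ occurs in that equation and in no other. Hence a dependent set of
equations has a common solution only if the offsets lie on one of finitely many hyperplanes. We
adjust the offsets to avoid these before choosing $K$. The arbitrarily small adjustment used for $K$
preserves this.

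\medskip\noindent\emph{The curved identity.}
For $\kappa\ne0$, give $\R\times\R^n$ the bilinear form
$\langle(a,X),(a',X')\rangle=aa'/\kappa+X\cdot X'$. The lines through the vectors $(1,X)$ with
$1+\kappa|X|^2>0$ form the Klein or gnomonic chart of the space of curvature $\kappa$. Distances are
determined by inner products, and they tend to Euclidean distances as $\kappa\to0$.

For small $\delta>0$, give each pleat $j$ a partner $j'$ in the same family, with
\[
v_{j'}=-(1-\delta)v_j,\qquad c_{j'}=2J_j/\delta,\qquad\beta_{j'}=\delta y_j/2 .
\]
Put $\hat x=(1,x)$, and $\hat v_k=(-\kappa c_k,v_k)$ for every pleat or partner $k$. Then
$\langle\hat v_k,\hat x\rangle=v_k\cdot x-c_k$. If $\delta$ is small and then $|\kappa|$ is small, the
numbers $\langle\hat v_k,\hat v_k\rangle$ are positive, and distinct within each family. Define
$\hat H$ and $\hat F_t$ by the formulas for $H$ and $F_t$, using $\hat x$, $\hat v_k$, $(0,e)$ and the
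new form. Let $\hat g_k=\langle\hat v_k,\hat x\rangle-(\hat H\beta)_k$.

The proof of Lemma~\ref{lem:identity} uses only that the form is symmetric and bilinear, and that $e$
is a unit vector orthogonal to $x$ and the $v_k$. So the identity holds here too. By polarization, for
two values $z,\tilde z$ of the unknowns, the only part of
$\langle\hat F_t(z),\hat F_t(\tilde z)\rangle$ that depends on $t$ is
\begin{equation}\label{eq:polar}
-\frac12\sum_k\hat m_k\bigl(\beta_k(z)\,\hat g_k(\tilde z)+\beta_k(\tilde z)\,\hat g_k(z)\bigr).
\end{equation}

\medskip\noindent\emph{The perturbation.}
At $\kappa=0$ we have $\hat H_{jj'}=2/\delta$ and $\hat H_{j'j}=2-2/\delta$, while all other entries stay
bounded as $\delta\to0$. Let $\kappa\to0$ and then $\delta\to0$. As affine functions of $(x,\beta,y)$,
\[
\hat g_j\to g_j-y_j,\qquad \tfrac\delta2\,\hat g_{j'}\to\beta_j-J_j,\qquad \hat F_t\to(1,F_t).
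\]
Replace (ii) by $\hat g_j=0$ and (iv) by $\frac\delta2\hat g_{j'}=0$. At each vertex of $\Sigma$, take all
the equations that hold there. By independence, their replacements have a nearby solution $z$. Unless the
vertex is \emph{dented}, meaning that it is in the bottom copy and has $\chi>0$, let its position at time
$t$ be $\hat F_t(z)$.

At a vertex on $\partial K$, we use the same $z$ for both sheets. This is possible by
Lemma~\ref{lem:agree}. The same equations hold on both sheets there, and for each dike pleat they are
exactly (i) and (iii). So the dike pleats and their partners have amplitude zero, and their differing
offsets play no role.

Now take a $d$-dimensional cell. Its replaced equations define a $d$-dimensional affine space. On this
space, for every pleat or partner $k$, either $\beta_k$ or $\hat g_k$ vanishes identically. Hence
\eqref{eq:polar} vanishes, and the image of the space under $\hat F_t$ is a hyperplane that moves by
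isometries. These extend continuously to isometries of the ambient space, starting from the identity at
$t=1$. They carry along all undented vertices in the cell. A dented vertex is interior to its cell. We give
it its Euclidean position at $t=1$ and move it by the same isometries.

Every simplex now moves rigidly. At $t=1$ the vertices are arbitrarily close to those of $P_1$, so the
polyhedron is embedded for $t$ near $1$. The distance between the two copies of $x_*$ takes different values
at times $1$ and $t_1$, as it does in the Euclidean limit. Their vectors have constant norms, and their
inner product is rational in $t$. So this distance is strictly monotone on a short interval starting at
$1$, and we have a flexor. Either sign of $\kappa$ is allowed, and rescaling to curvature $\pm1$ makes the
diameter $O(\sqrt{|\kappa|})$.
\end{proof}

\section{Conclusion}

Embedded flexible polyhedra exist in Euclidean space (Theorem~\ref{thm:euclid}), and in arbitrarily small
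balls of hyperbolic and spherical space (Theorem~\ref{thm:curved}), in every dimension $n\ge3$. In
particular, the higher-dimensional bellows theorem \cite{GaiBellows}, which keeps the generalized volume of a
flexible polyhedron in $\R^n$ constant, applies in each dimension to a moving solid with an ordinary volume.

Our flexors are closed PL manifolds, but we have not determined their topological type. We do not know
whether $K$ can be taken to be a ball, which would make them spheres in every dimension. The construction also
uses a very large number of faces and guarantees only a short motion. It would be interesting to know how few
vertices a flexor in $\R^n$ can have.

\end{document}
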